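\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Stark's conjecture for multiquadratic extensions]{Stark's conjecture for multiquadratic extensions and hyperbolic orbifolds}
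\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/k$ be an abelian extension of number fields of exponent $2$. We prove Stark's rank one conjecture for $K/k$ in full, including the condition that a root of the Stark unit is abelian over $k$, with no restriction on the base field or on the set of places. This settles the cases left open by Dummit, Sands and Tangedal. An index formula reduces the problem to the case where $k$ has exactly one complex place and $K$ is as large as its ramification allows. In that case we express the Stark unit through the complex lengths of the singular loci of arithmetic hyperbolic $3$-orbifolds, and we deduce the abelian condition from the topology of these orbifolds.
\end{abstract}

\maketitle

\section{Introduction}

Consider an abelian extension of number fields $K/k$ with group $G$, and a finite set $S$ of at least two places of $k$ that includes the infinite places and those ramified in $K$. Suppose that a place $v \in S$ is totally split in $K$, and choose a place $w$ above it. Write $W$ for the number of roots of unity of $K$, and $L_S(s,\chi)$ for the $L$-function of a character $\chi$ of $G$ without its Euler factors at $S$. Absolute values are normalized, so that $|x|_w = |x|^2$ if $w$ is complex. The following conjecture is due to Stark \cite{stark}; we give it in the form of \cite[Conj.~IV.2.2]{tate}.

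\begin{conjecture*}[\sc Stark]
There is an $S$-unit $\varepsilon$ of $K$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every character $\chi$ of $G$,
\[
L'_S(0,\chi) = -\frac{1}{W}\sum_{g \in G}\chi(g)\log|\varepsilon^g|_w .
\]
\item If $|S| \geq 3$, then $|\varepsilon|_{w'} = 1$ for all $w' \nmid v$. If $S = \{v,v_0\}$, then $|\varepsilon|_{w'}$ is the same for all $w' \mid v_0$.
\item The field $K(\varepsilon^{1/W})$ is abelian over $k$.
\end{enumerate}
\end{conjecture*}

Stark proved the conjecture when $k$ is $\Q$ or an imaginary quadratic field. For finite $v$ it is the Brumer--Stark conjecture, established in \cite{dk,dksw}. For infinite $v$, recent progress concerns base fields of small degree. Radchenko and Wheeler \cite{rw} proved the algebraicity of the predicted units over real quadratic fields, and Zhang \cite{zhang} proved the conjecture for cyclotomic extensions of complex cubic fields, for suitable $S$.

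Over an arbitrary base field, the conjecture holds for quadratic extensions \cite[Th.~IV.5.4]{tate}. The next case is that of multiquadratic extensions, that is $G \simeq (\Z/2\Z)^m$. The class number formula then gives each $L'_S(0,\chi)$, and the difficulty is to assemble the units of the quadratic subextensions into a single unit. Sands \cite{sands1} studied this problem for finite $v$. Dummit, Sands and Tangedal \cite{dst} proved the equality in~(1) for all multiquadratic extensions. They obtained the full conjecture for biquadratic extensions and in many other cases, but part~(3) remained open in general. For large enough sets $S$, there are also results in higher rank by Sands \cite{sands2} and by Bullach and Mac\'ias Castillo \cite{bmc}.

In this paper we prove the conjecture for all multiquadratic extensions (Theorem~\ref{th:main}). Let $\rho$ be the $2$-rank of the $S$-class group of $k$. Kummer theory gives $m \leq |S|+\rho$. In Section~2 we prove an index formula and deduce the conjecture when this inequality is strict (Proposition~\ref{prop:generic}). As in the works just quoted, the point is that the $L$-values are highly divisible by $2$. When $m = |S|+\rho$, this method falls short by a factor $2$. In Section~3 we show that we may then assume that $k$ has exactly one complex place. Such fields are the trace fields of arithmetic Kleinian groups.

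Section~4 is independent of $L$-functions. We attach an algebraic number to the singular locus of a closed hyperbolic $3$-orbifold, arithmetic or not, and prove that an odd power of it is abelian over the field of definition (Theorem~\ref{th:orbifold}). In the last section we express the $W$-th root of the Stark unit through these numbers, which supplies the missing factor $2$.

\section{An index formula}

\noindent\textbf{Except in Section~4, we suppose that $G \simeq (\Z/2\Z)^m$.}

\smallskip

Let $\Omega$ be an algebraic closure of $K$ and let $k^{\rm ab} \subset \Omega$ be the maximal abelian extension of $k$. We write $\Q\otimes\Omega^\times$ additively and denote by $\A$ the image of $(k^{\rm ab})^\times$ in it. For an intermediate field $F$ of $K/k$, let $U_F$ be its group of $S$-units and $X_F$ the group of divisors of degree $0$ supported on the places of $F$ above $S$. The map $\lambda(u) := -\sum_{w'}\log|u|_{w'}\,w'$ is an isomorphism from $\mathbb{R}\otimes U_F$ to $\mathbb{R}\otimes X_F$.

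For a character $\chi$, let $e_\chi$ be its idempotent, $k_\chi$ the field it cuts out, and $r(\chi) \geq 1$ the order of vanishing of $L_S(s,\chi)$ at $0$. Then $r(\chi) = \dim e_\chi(\Q\otimes U_K)$. This number is $|S|-1$ if $\chi = 1$, and otherwise it is the number of places of $S$ split in $k_\chi$ \cite[Prop.~I.3.4]{tate}. Choose a place $w_0$ of $K$ above $S\setminus\{v\}$ and define $\theta \in \mathbb{R}\otimes U_K$ by
\[
\lambda(\theta) = \sum_\chi L'_S(0,\chi)\,e_\chi(w-w_0).
\]
Thus $e_\chi\theta = 0$ if $r(\chi) > 1$, and in all cases
\begin{equation}\label{eq:theta}
\log|e_\chi\theta|_w = -2^{-m}L'_S(0,\chi).
\end{equation}
Parts (1) and (2) of the conjecture say that $W\theta$ is the image of $\varepsilon$.

Let $\gt \notin S$ be a prime of $k$ not dividing $W$, and put $\delta_\gt := 1-N\gt\cdot\mathrm{Fr}_\gt^{-1} \in \Z[G]$. Let $U_{F,\gt}$ be the torsion-free group of elements of $U_F$ congruent to $1$ modulo $\gt$. Let $\Cl_{F,\gt}$ be the ray class group modulo $\gt$ of the $S$-integers of $F$.

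\begin{proposition}[{\cite[Prop.~IV.1.2]{tate}}]\label{prop:tate}
For $x \in \Q\otimes U_K$, the following conditions are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Wx$ is the image of some $\varepsilon \in U_K$ with $K(\varepsilon^{1/W})/k$ abelian.
\item $x \in \A$.
\item $\delta_\gt x \in U_{K,\gt}$ for almost all $\gt$.
\end{enumerate}
\end{proposition}

We will see in a moment that $\theta \in \Q\otimes U_K$. So the conjecture is the assertion that $\theta \in \A$.

Fix $\gt$ and a prime number $p$. We use the modified Tate sequence of Burns, Kurihara and Sano \cite[\S\S 2 and 5]{bks}. It consists of a free $\Z_p[G]$-module $P$ of finite rank $d$ and an endomorphism $\psi$ of $P$ with the following properties.
\begin{itemize}
\item The kernel of $\psi$ is $\Z_p\otimes U_{K,\gt}$.
\item For a subgroup $H$ with fixed field $F$, the cokernel $\Sigma_F$ of $\psi$ on $P^H$ fits in an exact sequence of $G$-modules
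\[
0 \to \Z_p\otimes\Cl_{F,\gt} \to \Sigma_F \to \Z_p\otimes X_F \to 0 .
\]
\item The norm maps between the modules $P^H$ induce the restriction of places on the modules $X_F$.
\end{itemize}

Since $v$ is totally split, the places above $v$ span a free $\Z_p[G]$-module of rank one, and $P$ maps onto it through $X_K$. So we can choose a basis $b_1,\dots,b_d$ of $P$ such that $b_1$ maps to $w-w_0$ and the images of $b_2,\dots,b_d$ have no component above $v$. The first row of the matrix of $\psi$ is then zero. Let $M_j$ be the minor obtained by deleting that row and the $j$-th column, and put
\[
\eta := \sum_{j=1}^d(-1)^jM_jb_j \in \ker\psi .
\]
The comparison of Stark units with such vectors of minors goes back to Burns \cite{burns}. The next lemma is a form of the quadratic case of the conjecture; compare \cite[Th.~IV.5.4]{tate} and \cite[\S 3]{rubin}.

\begin{lemma}\label{lem:index}
We have $\theta \in \Q\otimes U_K$. For every $\chi$ there is $c_\chi \in \Z_p^\times$ such that $e_\chi\delta_\gt\theta = c_\chi e_\chi\eta$.
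\end{lemma}

\begin{proof}
On the $\Z_p$-module $P^\chi$ with basis $(2^me_\chi b_j)_j$, the map $\psi$ has matrix $\chi(\psi)$, and its kernel has rank $r(\chi)$. If $r(\chi) > 1$, both sides vanish.

Suppose that $r(\chi) = 1$. Let $u$ generate the subgroup of $U_{K,\gt}$ on which $G$ acts by $\chi$. Let $\Sigma_\chi$ be the cokernel of $\chi(\psi)$ and $D$ the order of its torsion subgroup. The minors $\chi(M_j)$ generate the ideal $D\Z_p$, so $2^me_\chi\eta \in \Z_p^\times Du$. By \eqref{eq:theta}, it suffices to show that
\begin{equation}\label{eq:D}
\chi(\delta_\gt)L'_S(0,\chi) = \pm D'\log|u|_w
\end{equation}
for a rational number $D'$ with the same $p$-adic valuation as $D$.

The leading coefficient at $0$ of the $S$-truncated, $\gt$-modified zeta function of $F$ is $\pm|\Cl_{F,\gt}|R_{F,\gt}$, where $R_{F,\gt}$ is the covolume of $\lambda(U_{F,\gt})$ relative to $X_F$ \cite{gross}. If $\chi = 1$, this is \eqref{eq:D} with $D' = |\Cl_{k,\gt}|$.

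Otherwise put $F := k_\chi$, and let $\mathcal{N}$ be the norm of $F/k$. The only place of $S$ split in $F$ is $v$, so the kernel of the surjection $X_F \to X_k$ is generated by the difference $w-\bar w$ of the two places above $v$. Hence
\[
R_{F,\gt}/R_{k,\gt} = \pm(U_{k,\gt}:\mathcal{N}U_{F,\gt})\log|u|_w ,
\]
and the equality \eqref{eq:D} holds with $D' = (U_{k,\gt}:\mathcal{N}U_{F,\gt})\,|\Cl_{F,\gt}|/|\Cl_{k,\gt}|$. On the other hand, the snake lemma for $0 \to P^\chi \to P^{\ker\chi} \to P^G \to 0$ gives an exact sequence
\[
0 \to \Z_p\otimes(U_{k,\gt}/\mathcal{N}U_{F,\gt}) \to \Sigma_\chi \to \Sigma_F \to \Sigma_k \to 0 .
\]
The module $\Sigma_\chi$ has rank one, and $2^me_\chi b_1$ maps to $w-\bar w$. So the sequence of torsion-free quotients is exact, and therefore so is the sequence of torsion subgroups. Comparing orders shows that $D$ is the $p$-part of $D'$.
\end{proof}

Let $\Sel \subset k^\times/k^{\times2}$ be the group of classes with even valuation outside $S$. It is an extension of the $2$-torsion of the $S$-class group by $U_k/U_k^2$, so it has order $2^{|S|+\rho}$. Since $K/k$ is unramified outside $S$, we have $K \subset k(\sqrt{\Sel})$. Hence $m \leq |S|+\rho$.

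\begin{proposition}\label{prop:generic}
We always have $2\theta \in \A$. If $m < |S|+\rho$, then $\theta \in \A$.
\end{proposition}

\begin{proof}
If $p$ is odd, Lemma~\ref{lem:index} shows that $\delta_\gt\theta \in P$. Let $p = 2$. All the matrices $\chi(\psi)$ have the same reduction modulo $2$, whose corank is $\dim\Sigma_k/2\Sigma_k \geq |S|-1+\rho$. So their minors of size $d-1$ are divisible by $2^{|S|+\rho-2}$. Since every $c_\chi$ is odd and $2^me_\chi \in \Z[G]$, we obtain
\[
\delta_\gt\theta-\eta = \sum_\chi(c_\chi-1)e_\chi\eta \in 2^{|S|+\rho-1-m}P .
\]
For every $p$, the kernel of $\psi$ is saturated in $P$. Hence $2\delta_\gt\theta \in U_{K,\gt}$, and $\delta_\gt\theta \in U_{K,\gt}$ if $m < |S|+\rho$. Now apply Proposition~\ref{prop:tate}.
\end{proof}

\section{The exceptional extensions}

There remains the case $K = k(\sqrt{\Sel})$, which puts strong constraints on $v$ and $S$.

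\begin{lemma}\label{lem:exc}
If $K = k(\sqrt{\Sel})$, then $v$ is complex and $S$ contains the primes above $2$.
\end{lemma}

\begin{proof}
Since $-1 \in \Sel$, the place $v$ is not real. Suppose that it is finite, and consider its class in the $(S\setminus\{v\})$-class group. If this class is a square, then $\Sel$ contains an element of odd valuation at $v$. If it is not, class field theory gives an unramified quadratic extension of $k$ in which $v$ is inert, and this extension lies in $k(\sqrt{\Sel})$. Both conclusions contradict the splitting of $v$ in $K$. So $v$ is complex.

Let $J$ be the id\`ele group of $k$. The product of the Hilbert symbols identifies $k^\times/k^{\times2}$ with the dual of the compact group $J/k^\times J^2$. For $\gq \notin S$, let $N_\gq$ be the group of units of $k_\gq$ whose square roots generate an unramified extension. The group $N := \prod_{\gq\notin S}N_\gq$ is compact, and its annihilator is $\Sel$.

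Suppose that $\gp \mid 2$ is not in $S$, and choose a unit $u$ of $k_\gp$ outside $N_\gp$. Since $K/k$ is unramified at $\gp$, the id\`ele $u$ is orthogonal to $\Sel$. Therefore $u \in aNJ^2$ for some $a \in k^\times$. Then $a \in \Sel$ and $k(\sqrt a)/k$ is ramified at $\gp$, a contradiction.
\end{proof}

In the situation of the lemma, if $k$ has a second complex place, then $|S| \geq 3$ and $r(\chi) \geq 2$ for all $\chi$, so $\theta = 0$. If $k$ is imaginary quadratic, the conjecture is Stark's theorem, see \cite{stark} and \cite[\S IV.3]{tate}. We are thus reduced to the following assumptions.
\begin{enumerate}[label=(E\arabic*)]
\item The place $v$ is the only complex place of $k$, and $k$ has a real place.
\item The set $S$ contains the primes above $2$.
\item We have $K = k(\sqrt{\Sel})$, that is $m = |S|+\rho$.
\end{enumerate}

\section{Singular loci}

\noindent\textbf{In this section $k$ is any number field, and $\Omega$ is embedded in $\C$.}

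\smallskip

Let $B$ be a quaternion algebra over $k$. The group $B^\times/k^\times \subset \PGL_2(\C)$ acts on hyperbolic space $\mathbb{H}^3$; see \cite{mr} for background. For a loxodromic element $g$, let $t(g) \in \Omega^\times$ be the ratio of its eigenvalues, chosen so that $|t(g)| > 1$. If $Z$ is a discrete subgroup of $B^\times/k^\times$ that preserves a geodesic and contains a loxodromic element $g$, we put
\[
s(Z) := \frac{1}{2\,(Z:\langle g\rangle)}\otimes t(g) \in \Q\otimes\Omega^\times .
\]
This does not depend on $g$. For a subgroup $Z'$ of finite index we have
\begin{equation}\label{eq:mult}
s(Z') = (Z:Z')\,s(Z).
\end{equation}

Let $\Lambda \subset B^\times/k^\times$ be discrete and cocompact in $\PGL_2(\C)$. It has finitely many conjugacy classes of involutions $\gamma$. The centralizer $Z_\Lambda(\gamma)$ is the stabilizer of the axis of $\gamma$, and it acts cocompactly on this axis. We define
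\[
s(\Lambda) := \sum_{[\gamma]}s(Z_\Lambda(\gamma)).
\]
This section is devoted to the following theorem.

\begin{theorem}\label{th:orbifold}
Some odd multiple of $s(\Lambda)$ lies in $\A$. If every finite subgroup of $\Lambda$ is a $2$-group, then $s(\Lambda) \in \A$.
\end{theorem}

\begin{proof}
We first show that the second assertion implies the first. By Selberg's lemma, $\Lambda$ has a finite quotient with torsion-free kernel. Let $\Lambda'$ be the preimage of a Sylow $2$-subgroup of this quotient. Each involution $\gamma$ has an odd number $n_\gamma$ of fixed points on $\Lambda/\Lambda'$. For $j \geq 1$, the second assertion applies to the stabilizer of every point of $(\Lambda/\Lambda')^j$. Summing over the orbits and using \eqref{eq:mult}, we get
\[
\sum_{[\gamma]}n_\gamma^j\,s(Z_\Lambda(\gamma)) \in \A .
\]
The constant term $c$ of the polynomial $\prod_{[\gamma]}(X-n_\gamma)$ is odd, and it follows that $c\,s(\Lambda) \in \A$.

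From now on the finite subgroups of $\Lambda$ are $2$-groups, so they are cyclic or dihedral. The singular locus of $\Lambda\backslash\mathbb{H}^3$ is then a trivalent graph, whose \emph{edges} are circles or arcs between vertices. An edge $e$ has a cyclic stabilizer of order $n_e$. The three \emph{ends} of arcs at a vertex have orders $(n,2,2)$, where $n \geq 2$ is a power of $2$. An axis through a vertex is reversed by a half-turn fixing that vertex, so every axis maps onto a single edge. Hence the edges correspond bijectively to the classes $[\gamma]$.

\smallskip

We set up coordinates. Identify $B\otimes_k\Omega$ with Hamilton's algebra $\Omega\oplus\Omega\qi\oplus\Omega\qj\oplus\Omega\qk$. We call its elements of reduced norm $1$ \emph{frames}, and write $\tilde\Lambda$ for the preimage of $\Lambda$ in the group of frames. The real quaternions of norm $1$ fix a point $o \in \mathbb{H}^3$, whose tangent space we identify with the real pure quaternions. The \emph{ray} of a frame $f$ is the image under $f$ of the geodesic ray leaving $o$ in the direction $\qk$. Put
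\begin{gather*}
T := \{x+y\qk : x,y \in \Omega,\ x^2+y^2 = 1\},\qquad \nu(x+y\qk) := x+y\sqrt{-1},\\
R(x) := \cos2\pi x+\qk\sin2\pi x \in T \quad(x \in \Q/\Z),\qquad \varpi := \tfrac12(1+\qi+\qj+\qk).
\end{gather*}
The group $T$ acts by screw motions along the geodesic through $o$ with direction $\qk$, and $R(x)$ is the rotation of angle $4\pi x$. We choose $\sqrt{-1}$ so that $|\nu| > 1$ on the motions that advance in the direction $\qk$. Conjugation by $\varpi$ sends $\qk$ to $\qi$, $\qi$ to $\qj$, and $\qj$ to $\qk$.

For each vertex $y$, of type $(n,2,2)$, choose a lift to $\mathbb{H}^3$. Choose a frame $f$ such that the stabilizer of this lift in $\tilde\Lambda$ is $f\langle R(1/2n),\qi\rangle f^{-1}$.\footnote{Such an $f$ exists over $\C$, hence over $\Omega$.} We attach to the three ends at $y$ the frames
\[
f_0 := f,\qquad f_1 := f\varpi,\qquad
f_2 := \begin{cases}f\varpi^2 & \text{if } n = 2,\\ fR(1/4n)\varpi & \text{if } n \geq 4.\end{cases}
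\]
After applying $f^{-1}$, their rays have the directions $\qk$, $\qi$ and $\qi\cos(\pi/n)+\qj\sin(\pi/n)$. For an end $h$ of an arc $e$, let $m_h \in \Lambda$ be the image of $f_hR(1/2n_e)f_h^{-1}$. At each vertex we have $m_0m_1m_2 = 1$.

Let $e$ be an arc with ends $h$ and $h'$, and put $m_e := m_h$. Follow the ray of $f_h$ to the next vertex. Choose $g_e \in \tilde\Lambda$ so that the ray of $g_ef_{h'}$ starts at that vertex and points backwards. Then
\begin{equation}\label{eq:arc}
g_ef_{h'} = f_h\,r_e\,\qi\qquad\text{with } r_e \in T,\ |\nu(r_e)| > 1,
\end{equation}
and $g_em_{h'}g_e^{-1} = m_h^{-1}$. For a circle $e$, choose a frame $f$ and $r_e \in T$ with $|\nu(r_e)| > 1$ such that the stabilizer of an axis above $e$ is generated by the images of
\[
m_e := fR(1/2n_e)f^{-1}\qquad\text{and}\qquad g_e := fr_ef^{-1}.
\]

The contribution of an edge $e$ to $s(\Lambda)$ is $\frac{1}{n_e}\otimes\nu(r_e)$. Indeed, for a circle, $t(g_e) = \nu(r_e)^2$ and $\langle g_e\rangle$ has index $n_e$ in the centralizer. For an arc, the half-turns $f_h\qi f_h^{-1}$ and $f_hr_e\qi r_e^{-1}f_h^{-1}$ at its two ends lie in $\tilde\Lambda$. Their product has $t = \nu(r_e)^4$ and generates a subgroup of index $2n_e$.

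Choose $x_e \in T$ with $x_e^{n_e} = r_e$, and put $\xi := \prod_ex_e$. Then $s(\Lambda)$ is the image of $\nu(\xi)$. Let $\Gal(\Omega/k)$ act on quaternions through their coordinates. Since $\sqrt{-1} \in k^{\rm ab}$, it is enough to prove that
\begin{equation}\label{eq:goal}
\sigma\tau(\xi) = \tau\sigma(\xi)\qquad\text{for all } \sigma,\tau \in \Gal(\Omega/k).
\end{equation}
We do this through three claims. The first contains all the topology.

\begin{claim}\label{claim:top}
Let $\alpha,\beta : \Lambda \to \Z/2\Z$ be homomorphisms, with values represented by $0$ and $1$. At a vertex $y$ write $\alpha_j := \alpha(m_j)$ and $\beta_j := \beta(m_j)$. Put
\begin{align*}
A &:= \sum_e\big(\alpha(m_e)\beta(g_e)+\beta(m_e)\alpha(g_e)\big),\\
P_y &:= 2(\alpha_0\beta_1+\alpha_2\beta_2)+\alpha_0\beta_0+\alpha_1\beta_1+\alpha_2\beta_2 .
\end{align*}
Then $2A \equiv \sum_yP_y \pmod 4$.
\end{claim}

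Let $M$ be the complement of an open regular neighbourhood of the singular locus. It is a compact $3$-manifold with a covering of group $\Lambda$. So $\alpha$ and $\beta$ define classes in $H^1(M,\Z/2\Z)$, and
\[
\langle\alpha\cup\beta,[\partial M]\rangle = 0 .
\]
We evaluate the left-hand side on a cell decomposition of $\partial M$ whose $1$-cells are labelled by their monodromy in $\Lambda$. A $2$-cell with boundary word $a_1^{\epsilon_1}\cdots a_l^{\epsilon_l}$, where $\epsilon_i = \pm1$, contributes\footnote{This is the value of the word on the standard lifts of the $a_i$ to the central extension of $\Lambda$ defined by the cocycle $(a,b) \mapsto \alpha(a)\beta(b)$.}
\[
\sum_{i<j}\alpha(a_i)\beta(a_j)+\sum_{\epsilon_i=-1}\alpha(a_i)\beta(a_i).
\]

The surface $\partial M$ consists of a torus for each circle, a pair of pants for each vertex and an annulus for each arc. The torus of a circle $e$ has the boundary word $m_eg_em_e^{-1}g_e^{-1}$, and contributes the term of $A$ indexed by $e$.

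At a vertex, the three chosen rays span a triangle $D$ on a small sphere. We take as $0$-cell the image of a point inside $D$. The translates of $D$ under the stabilizer and their mirror images tile the sphere. The translates adjacent to one of the mirror images are $D$, $m_0D$ and $m_0m_1D$. Joining their base points gives a triangular $2$-cell with boundary word $m_0m_1m_2$, whose sides are loops around the three holes of the pair of pants. Since $\alpha_0+\alpha_1 \equiv \alpha_2$, this cell contributes $\alpha_0\beta_1+\alpha_2\beta_2$.

What is left is one annulus for each arc $e$. Cutting it along a $1$-cell labelled $g_e$ gives a square with boundary word $m_hg_em_{h'}g_e^{-1}$. It contributes the term of $A$ indexed by $e$, plus $\alpha(m_e)\beta(m_e)$. Altogether
\[
A+\sum_y(\alpha_0\beta_1+\alpha_2\beta_2)+\sum_{e\text{ arc}}\alpha(m_e)\beta(m_e) \equiv 0 \pmod 2 .
\]
Each arc has two ends, so multiplying by $2$ gives the claim.

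\smallskip

We now describe the Galois action. Let $\sigma \in \Gal(\Omega/k)$. There is $\kappa \in \hat\Z^\times$ with $\kappa \equiv 1 \pmod 4$ and $\sigma(R(x)) = R(\kappa x)$ for all $x$. Up to sign, $\kappa$ is the value of the cyclotomic character at $\sigma$.

By the Skolem--Noether theorem, there is a frame $a_\sigma$ with $a_\sigma\sigma(b)a_\sigma^{-1} = b$ for all $b \in B$. The elements of $\tilde\Lambda$ have the form $b/\sqrt{\mathrm{nrd}\,b}$ with $b \in B^\times$. Hence there is a homomorphism $\alpha : \Lambda \to \Z/2\Z$ such that
\[
a_\sigma\sigma(g)a_\sigma^{-1} = (-1)^{\alpha(g)}g\qquad(g \in \tilde\Lambda).
\]
For a frame $f$, put $q(f) := f^{-1}a_\sigma\sigma(f)$. For any frame $c$ and any $g \in \tilde\Lambda$ we have
\begin{equation}\label{eq:q}
q(fc) = c^{-1}q(f)\sigma(c),\qquad q(gf) = (-1)^{\alpha(g)}q(f).
\end{equation}
In particular,
\begin{equation}\label{eq:conj}
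q(f)\,\sigma(c)\,q(f)^{-1} = (-1)^{\alpha(fcf^{-1})}c\qquad\text{if } fcf^{-1} \in \tilde\Lambda .
\end{equation}

Let $f$ be a frame attached to an edge $e$, and put $\delta_e := (-1)^{\alpha(m_e^{n_e/2})}$. Taking $c = \qk$ in \eqref{eq:conj} shows that conjugation by $q(f)$ raises the elements of $T$ to the power $\delta_e$. Taking $c = R(1/2n_e)$ then shows that
\begin{equation}\label{eq:b}
b_e := (\kappa-\delta_e)/n_e\ \text{ lies in } \hat\Z,\qquad b_e \equiv \alpha(m_e) \pmod 2 .
\end{equation}

At a vertex, \eqref{eq:conj} shows that $q(f_0)$ commutes up to sign with $\qi$ and $\qk$. So it belongs to $Q_8 := \{\pm1,\pm\qi,\pm\qj,\pm\qk\}$. If $n = 2$, then \eqref{eq:q} gives
\begin{equation}\label{eq:klein}
q(f_j) = \varpi^{-j}q(f_0)\varpi^j .
\end{equation}
If $n \geq 4$, the end $0$ has $\delta = 1$, so $q(f_0)$ is a power of $\qk$. Writing $b := (\kappa-1)/n$, we get from \eqref{eq:q}
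\begin{equation}\label{eq:dihedral}
q(f_0) = \qk^x,\qquad q(f_1) = \qj^x,\qquad q(f_2) = \qj^{x+b}
\end{equation}
for some $x \in \Z/4\Z$. Thus, for every end $h$ of an arc $e$, we can write
\[
q(f_h) = \qi^{\iota}\,\qk^{l_h}\qquad\text{with } \iota \in \{0,1\},\quad (-1)^\iota = \delta_e,\quad l_h \in \Z/4\Z .
\]
We also put $b_h := b_e$. For a second element $\tau$, we write $\beta$ in place of $\alpha$ and mark the other quantities with a prime. For a vertex $y$ we put
\[
V_y := \sum_{j=0}^2\,(b_jl'_j-b'_jl_j) \in \Z/4\Z .
\]

\begin{claim}\label{claim:comm}
We have $\sigma\tau(\xi) = \tau\sigma(\xi)\,R\big(\tfrac14(2A-\sum_yV_y)\big)$.
\end{claim}

Let $e$ be an arc. Applying $q$ to \eqref{eq:arc} and using \eqref{eq:q}, we find
\[
\sigma(r_e) = (-1)^{\alpha(g_e)}q(f_h)^{-1}r_e\,\qi\,q(f_{h'})\,\qi^{-1}
= (-1)^{\alpha(g_e)}r_e^{\delta_e}\,\qk^{-l_h-l_{h'}} .
\]
So $\sigma(r_e) = r_e^{\delta_e}R(z_e)$ with $z_e = \frac12\alpha(g_e)-\frac14(l_h+l_{h'})$. For a circle, \eqref{eq:conj} gives the same formula with $z_e = \frac12\alpha(g_e)$.

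It follows that $\sigma(x_e) = x_e^{\delta_e}R(\zeta_e)$ for some $\zeta_e \in \Q/\Z$ with $n_e\zeta_e = z_e$, and likewise for $\tau$. Hence
\[
\frac{\sigma\tau(x_e)}{\tau\sigma(x_e)}
= R\big((\kappa-\delta_e)\zeta'_e-(\kappa'-\delta'_e)\zeta_e\big)
= R(b_ez'_e-b'_ez_e).
\]
Taking the product over all edges and using \eqref{eq:b} proves the claim.

\begin{claim}\label{claim:local}
We have $\sum_yV_y \equiv \sum_yP_y \pmod 4$.
\end{claim}

All computations are modulo $4$. The vector $(\alpha_0,\alpha_1,\alpha_2)$ is either zero or one of
\[
(0,1,1),\qquad(1,0,1),\qquad(1,1,0),
\]
and the same holds for $\beta$. If either vector is zero, then $P_y = 0$. Otherwise, with rows indexed by $\alpha$ and columns by $\beta$ in the above order, the values of $P_y$ are
\begin{equation}\label{eq:table}
\begin{pmatrix}0&3&1\\1&0&3\\3&1&0\end{pmatrix}.
\end{equation}
Put $u := (\kappa-1)/4$. For an end $j$ of order $2$ we have $b_j = \alpha_j+2u$.

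Suppose first that $n = 2$. Changing the sign of $q(f_0)$ adds $2$ to each $l_j$. This does not alter $V_y$, because $\sum_jb'_j$ is even. Up to this sign, \eqref{eq:klein} gives
\[
\begin{array}{c|cccc}
q(f_0) & 1 & \qk & \qi & \qj\\ \hline
(\alpha_0,\alpha_1,\alpha_2) & (0,0,0) & (0,1,1) & (1,0,1) & (1,1,0)\\
(l_0,l_1,l_2) & (0,0,0) & (1,3,0) & (0,1,3) & (3,0,1)
\end{array}
\]
In each case $\sum_jl_j$ is even, so the terms in $u$ and $u'$ disappear and $V_y = \sum_j(\alpha_jl'_j-\beta_jl_j)$. This is $0$ if either vector is zero, and otherwise it is given by \eqref{eq:table}. So $V_y = P_y$.

Suppose now that $n \geq 4$. With the notation of \eqref{eq:dihedral}, put $z := x+b$. Then $(l_0,l_1,l_2) = (x,-x,-z)$, and $b$, $x$, $z$ have the parities $\alpha_0$, $\alpha_1$, $\alpha_2$. The terms of $V_y$ in $u$ and $u'$ add up to $2(u'b-ub')$, which vanishes since $u = nb/4$ and $u' = nb'/4$. So
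\[
V_y = zx'-xz'+(\beta_1x-\alpha_1x')+(\beta_2z-\alpha_2z').
\]
Adding $2$ to $x$ or to $z$ changes both $V_y$ and $b\beta_0 = (z-x)\beta_0$ by $2\beta_0$. Similarly, adding $2$ to $x'$ or to $z'$ changes both $V_y$ and $b'\alpha_0$ by $2\alpha_0$. Hence $V_y-b\beta_0-b'\alpha_0$ can be computed by taking $(x,z,x',z') = (\alpha_1,\alpha_2,\beta_1,\beta_2)$. It equals
\[
\alpha_2\beta_1-\alpha_1\beta_2+(\alpha_1-\alpha_2)\beta_0+(\beta_1-\beta_2)\alpha_0 .
\]
This is $0$ if either vector is zero, and otherwise its values are
\[
\begin{pmatrix}0&3&1\\1&2&1\\3&3&2\end{pmatrix}.
\]
Comparing with \eqref{eq:table}, we obtain
\[
V_y-P_y = b\beta_0+b'\alpha_0+2\alpha_0\beta_0 .
\]
The right-hand side is even by \eqref{eq:b}, and it depends only on the arc of order $n$ that ends at $y$. Every arc of order at least $4$ has two ends, and each is the end $0$ of its vertex. So these differences cancel in pairs modulo $4$, and the claim is proved.

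\smallskip

The three claims give \eqref{eq:goal}, and the theorem follows.
\end{proof}

\section{Multiquadratic extensions}

We can now prove the main result.

\begin{theorem}\label{th:main}
Stark's conjecture holds for every multiquadratic extension of number fields $K/k$, and for every set $S$ and place $v$ as in the introduction.
\end{theorem}

\begin{proof}
By Sections 2 and 3 we may assume (E1), (E2) and (E3). Since $2\theta \in \A$, it suffices to show that an odd multiple of $\theta$ lies in $\A$. Embed $\Omega$ in $\C$ so as to induce $w$, and put $S' := S\setminus\{v\}$. We have $|S| \geq 3$, so $r(\chi) = 1$ exactly when $k_\chi$ is a quadratic extension in which no place of $S'$ splits.

If $|S'|$ is even, let $B$ be the quaternion algebra over $k$ ramified exactly at $S'$, and let $\Tree$ be a point. If $|S'|$ is odd, choose a finite prime $\gp_0 \in S'$. In that case let $B$ be ramified exactly at $S'\setminus\{\gp_0\}$, and let $\Tree$ be the barycentric subdivision of the tree of $\PGL_2(k_{\gp_0})$. In both cases $B$ is ramified at all real places, so it is a division algebra.

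Let $\mathcal{M}$ be a maximal order of $B$ over the $S$-integers of $k$, and let $\Gamma \subset B^\times/k^\times$ be its normalizer modulo $k^\times$. This $S$-arithmetic group is discrete and cocompact in $\PGL_2(\C)$ in the first case, and in $\PGL_2(\C)\times\PGL_2(k_{\gp_0})$ in the second. So it has finitely many orbits on the cells $c$ of $\Tree$, and each stabilizer $\Gamma_c$ is discrete and cocompact in $\PGL_2(\C)$. Put
\[
\mathbf{s} := \sum_{c \in \Gamma\backslash\Tree}(-1)^{\dim c}s(\Gamma_c).
\]
By Theorem~\ref{th:orbifold}, an odd multiple of $\mathbf{s}$ lies in $\A$. Let $\rho^+ \geq \rho$ be the $2$-rank of the narrow $S$-class group of $k$. The theorem will follow from the formula
\begin{equation}\label{eq:formula}
\theta = -2^{\rho^+-\rho}\,\mathbf{s}.
\end{equation}

For an involution $\gamma \in \Gamma$, let $L_\gamma \subset B$ be the quadratic field generated by a lift of $\gamma$, and let $Z_\gamma$ be the centralizer of $\gamma$ in $\Gamma$. The first step is the usual Euler--Poincar\'e argument, as in \cite{kottwitz}.

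\begin{claim}\label{claim:EP}
We have $\mathbf{s} = \sum s(Z_\gamma)$, where the sum runs over the conjugacy classes of involutions $\gamma \in \Gamma$ such that no place of $S'$ splits in $L_\gamma$.
\end{claim}

A place ramified in $B$ never splits in $L_\gamma$, so there is nothing to prove if $\Tree$ is a point. Otherwise, for a subgroup $Z$ of finite index in $Z_\gamma$, put
\[
E(Z) := \sum_{c \in Z\backslash\Tree^\gamma}(-1)^{\dim c}s(Z\cap\Gamma_c).
\]
By \eqref{eq:mult} we have $E(Z) = (Z_\gamma:Z)E(Z_\gamma)$. Summing in two ways over the finitely many $\Gamma$-orbits of pairs $(\gamma,c)$ with $\gamma c = c$ gives $\mathbf{s} = \sum_{[\gamma]}E(Z_\gamma)$.

Suppose that $\gp_0$ does not split in $L_\gamma$. Then $Z_\gamma$ lies in a compact subgroup of $\PGL_2(k_{\gp_0})$ and has finitely many orbits on the non-empty tree $\Tree^\gamma$. So this tree is finite and has Euler characteristic $1$. Taking for $Z$ a subgroup that acts trivially on it gives $E(Z_\gamma) = s(Z_\gamma)$.

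Suppose that $\gp_0$ splits in $L_\gamma$. Then $\Tree^\gamma$ contains the apartment of the torus defined by $L_\gamma$, and $Z := Z_\gamma\cap(L_\gamma^\times/k^\times)$ fixes an end of this apartment. Matching each vertex of $\Tree^\gamma$ with the edge that leaves it towards this end is a $Z$-equivariant bijection from vertices to edges. So $E(Z) = 0$, and the claim is proved.

\smallskip

An involution $\gamma \in \Gamma$ lifts to $b \in B^\times$ with $b^2 = -\mathrm{nrd}\,b$. Since $b$ normalizes $\mathcal{M}$, its reduced norm has even valuation outside $S$. By (E3), the field $L_\gamma$ is therefore isomorphic to some $k_\chi$. So Claim~\ref{claim:EP} gives
\[
\mathbf{s} = \sum_{r(\chi)=1}\mathbf{s}_\chi ,
\]
where $\mathbf{s}_\chi$ collects the classes with $L_\gamma \simeq k_\chi$.

Fix $\chi$ with $r(\chi) = 1$, put $L := k_\chi$, and denote its conjugation by $x \mapsto \bar x$. No place ramified in $B$ splits in $L$, so we may embed $L$ in $B$. The ratio of the eigenvalues of $x \in L^\times$ is then $(x/\bar x)^{\pm1}$. Let $I_k \subset I_L$ be the groups of fractional ideals of the rings of $S$-integers. Let $h$ be the order of the cokernel of $L^\times/k^\times \to I_L/I_k$, and let $Z_L$ be its kernel. The group $Z_L$ contains the rank one group $U_L/U_k$ with finite index.

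\begin{claim}\label{claim:count}
We have $\mathbf{s}_\chi = 2^{-\rho^+-1}h\,s(Z_L)$.
\end{claim}

This is a count of embeddings in the manner of Eichler; compare \cite{cf}. Write $L = k(b)$ with $b^2 \in k$, and let $\gamma$ be the class of $b$. By the Skolem--Noether theorem, every involution of $B^\times/k^\times$ with field isomorphic to $L$ is conjugate to $\gamma$. Moreover, the centralizer $\mathcal{Z}$ of $\gamma$ in $B^\times/k^\times$ contains $L^\times/k^\times$ with index $2$.

Let $\mathcal{V}$ be the set of maximal orders fixed by $\gamma$, and $\mathcal{V}_0$ the subset of those conjugate to $\mathcal{M}$. The classes that occur in $\mathbf{s}_\chi$ correspond to the orbits of $\mathcal{Z}$ on $\mathcal{V}_0$, with centralizers corresponding to stabilizers. By \eqref{eq:mult}, the element $2\mathbf{s}_\chi$ is the sum, over the orbits of $L^\times/k^\times$ on $\mathcal{V}_0$, of the values of $s$ on the stabilizers.

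Let $\gp \notin S$. We can scale $b$ so that $b^2$ is a unit at $\gp$. Then $b$ normalizes a local maximal order if and only if it belongs to it. By (E2) the prime $\gp$ is odd, so $b$ generates the ring of integers of $L_\gp$. The local maximal orders fixed by $\gamma$ are therefore the endomorphism rings of the fractional ideals of $L_\gp$. It follows that $I_L/I_k$ acts simply transitively on $\mathcal{V}$. So $L^\times/k^\times$ has $h$ orbits on $\mathcal{V}$, and every stabilizer is $Z_L$.

The algebra $B$ is split at $v$ and ramified at all real places. By strong approximation \cite[Chap.~III]{vigneras}, the reduced norm identifies the conjugacy classes of maximal orders with the narrow $S$-class group modulo squares. Call this group $C$; it has order $2^{\rho^+}$. The group $I_L$ acts on the classes of the orders in $\mathcal{V}$ through the norm $I_L \to C$.

This norm is surjective. Otherwise $L$ would lie in the class field of $C$, in which the finite primes of $S$ split. But $S$ has a finite prime, and that prime does not split in $L$. Hence exactly $h/2^{\rho^+}$ of the orbits lie in $\mathcal{V}_0$, which proves the claim.

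\begin{claim}\label{claim:cnf}
We have $L'_S(0,\chi) = 2^{|S|-1}h\log|s(Z_L)|_w$.
\end{claim}

This is equivalent to the formula in \cite[Th.~IV.5.4]{tate}. We check it, since the exact power of $2$ matters. For $F = k$ or $L$, let $h_F$, $R_F$ and $W_F$ be the $S$-class number, the $S$-regulator and the number of roots of unity. Choose $x \in U_L$ with $|x/\bar x| > 1$, and let $i$ be the index of $U_k\times\langle x\rangle$ in $U_L$.

In the regulator matrix of $U_k\times\langle x\rangle$, omit the column of $\bar w$. Add to the column of $w$ half the sum of the columns of the places above $S'$. By the product formula, the new column vanishes on $U_k$ and takes the value $\frac12\log|x/\bar x|_w = \log|x/\bar x|$ on $x$. On $U_k$, the other $|S|-1$ columns are twice the corresponding columns for $k$. Hence
\[
i\,\frac{R_L}{W_L} = 2^{|S|-1}\,\frac{R_k}{W_k}\,\log|x/\bar x| .
\]
Since $\log|s(U_L/U_k)|_w = i^{-1}\log|x/\bar x|$, the class number formula gives
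\[
L'_S(0,\chi) = 2^{|S|-1}\,\frac{h_L}{h_k}\,\log|s(U_L/U_k)|_w .
\]
The map from the $S$-class group of $k$ to that of $L$ has a cokernel of order $h$, and its kernel is isomorphic to $Z_L/(U_L/U_k)$. So $(h_L/h_k)\,s(U_L/U_k) = h\,s(Z_L)$ by \eqref{eq:mult}, and the claim follows.

\smallskip

The element $s(Z_L)$ is a rational multiple of $x/\bar x$, so $\mathbf{s}_\chi$ lies on the line $e_\chi(\Q\otimes U_K)$. By the last two claims, by \eqref{eq:theta}, and because $m = |S|+\rho$, we have
\[
2^{\rho^+-\rho}\log|\mathbf{s}_\chi|_w = 2^{-|S|-\rho}L'_S(0,\chi) = -\log|e_\chi\theta|_w \neq 0 .
\]
Therefore $e_\chi\theta = -2^{\rho^+-\rho}\mathbf{s}_\chi$. Summing over $\chi$ gives \eqref{eq:formula} and completes the proof.
\end{proof}

In rank one, Rubin's conjecture for all auxiliary sets $T$ is equivalent to Stark's \cite[Prop.~2.5]{rubin}. So we also have the following.

\begin{corollary}
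The Rubin--Stark conjecture holds in rank one for every multiquadratic extension of number fields. \qed
\end{corollary}

Every pair $(k,S)$ satisfying (E1) and (E2) gives an exceptional extension $k(\sqrt{\Sel})/k$, so such extensions occur over base fields of every degree at least $3$. For example, let $k := \Q(\sqrt[3]{2})$, and let $S$ consist of the two infinite places and the prime above $2$. Then $\rho = \rho^+ = 0$ and
\[
K = k\Big(\sqrt{-1},\ \sqrt{2},\ \sqrt{\sqrt[3]{2}-1}\,\Big).
\]
The algebra $B$ is Hamilton's algebra over $k$, the tree $\Tree$ is a point, and \eqref{eq:formula} reads $\theta = -s(\Gamma)$. In this case the Stark unit is read off from the singular locus of the single orbifold $\Gamma\backslash\mathbb{H}^3$.

\begin{thebibliography}{99}

\bibitem{bmc} D.~Bullach and D.~Mac\'ias Castillo, \emph{Annihilating class groups in $p$-elementary abelian extensions}, Math. Proc. Cambridge Philos. Soc. (2025).

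\bibitem{burns} D.~Burns, \emph{Congruences between derivatives of abelian $L$-functions at $s=0$}, Invent. Math. \textbf{169} (2007), 451--499.

\bibitem{bks} D.~Burns, M.~Kurihara and T.~Sano, \emph{On zeta elements for $\mathbb{G}_m$}, Doc. Math. \textbf{21} (2016), 555--626.

\bibitem{cf} T.~Chinburg and E.~Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. \textbf{60} (1999), 33--44.

\bibitem{dk} S.~Dasgupta and M.~Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. \textbf{197} (2023), 289--388.

\bibitem{dksw} S.~Dasgupta, M.~Kakde, J.~Silliman and J.~Wang, \emph{The Brumer--Stark conjecture over $\Z$}, arXiv:2310.16399.

\bibitem{dst} D.~S. Dummit, J.~W. Sands and B.~Tangedal, \emph{Stark's conjecture in multi-quadratic extensions, revisited}, J. Th\'eor. Nombres Bordeaux \textbf{15} (2003), 83--97.

\bibitem{gross} B.~H. Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{35} (1988), 177--197.

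\bibitem{kottwitz} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988), 629--646.

\bibitem{mr} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Math. 219, Springer, 2003.

\bibitem{rw} D.~Radchenko and C.~Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

\bibitem{rubin} K.~Rubin, \emph{A Stark conjecture ``over $\Z$'' for abelian $L$-functions with multiple zeros}, Ann. Inst. Fourier \textbf{46} (1996), 33--62.

\bibitem{sands1} J.~W. Sands, \emph{Galois groups of exponent two and the Brumer--Stark conjecture}, J. Reine Angew. Math. \textbf{349} (1984), 129--135.

\bibitem{sands2} J.~W. Sands, \emph{Popescu's conjecture in multi-quadratic extensions}, in: Stark's conjectures: recent work and new directions, Contemp. Math. 358, Amer. Math. Soc., 2004.

\bibitem{stark} H.~M. Stark, \emph{$L$-functions at $s=1$. IV. First derivatives at $s=0$}, Adv. Math. \textbf{35} (1980), 197--235.

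\bibitem{tate} J.~Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Progress in Math. 47, Birkh\"auser, 1984.

\bibitem{vigneras} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\bibitem{zhang} R.~Zhang, \emph{Stark units and cyclotomic Iwasawa theory over complex cubic fields}, arXiv:2611.33349.

\end{thebibliography}

\end{document}
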